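\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\vt}{\vartheta}
\newcommand{\jl}{\langle\ell\rangle}
\newcommand{\Fl}{\operatorname{Fl}}
\title{A complete Fisher--Hartwig expansion\\ for the circular beta ensemble}
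\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand to all orders the joint moments of the characteristic
polynomial of the circular beta ensemble, for every $\beta>0$ and all
complex root and jump exponents in the integrable range. The
singularities may approach one another in any pattern: the relative
remainder is an arbitrary negative power of $N\delta$, where $\delta$ is
their minimum distance. For pure root singularities this gives the
Fisher--Hartwig formula with relative error
$O(N^{-1}+(N\delta)^{-\min\{2,4/\beta\}})$, which is attained for every
$\beta$. At leading order we also allow a smooth complex background. This
proves the conjectures of Forrester and Frankel for such backgrounds,
together with their extension of Basor--Tracy type. The proofs use an exact
differential equation in the positions of the singularities, an induction
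over the scales of their mutual distances, and Gaussian integration by
parts in the Verblunsky coefficients.
\end{abstract}

\section{Introduction and main results}

At $\beta=2$, the average of a product over the particles of the circular
beta ensemble is a Toeplitz determinant. The effect of roots and jumps of
its symbol is described by the formulas of Fisher and Hartwig \cite{FH} and
of Basor and Tracy \cite{BT}. Forrester and Frankel \cite{FF} conjectured
an analogue for other values of $\beta$, and Chhaibi, M\'eliot, Najnudel
and Nikeghbali \cite{CMNN} recently proved it for real exponents. Their
main theorem has an error exponent which degenerates at the boundary of the
integrable range. It covers the natural regime $N\delta\to\infty$ only when
the negative exponents have sum greater than $-2$.

Theorem~\ref{thm:main} removes this restriction, admits arbitrary complex
root and jump exponents, and replaces the error bound by a complete
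expansion. Theorem~\ref{thm:background} adds a smooth complex background.

\subsection{The expansion for every \texorpdfstring{$\beta>0$}{beta > 0}}

Let $b=\beta/2$, and let $\sigma$ be the uniform probability on
$\T=\R/2\pi\Z$. The particles $\theta_1,\dots,\theta_N$ have density
proportional to $\prod_{r<s}|e^{i\theta_r}-e^{i\theta_s}|^\beta$. With
principal logarithms, put
\[
 P_N(z)=\prod_{r=1}^N(1-ze^{-i\theta_r}),\qquad
 L_N(\vt)=\sum_{r=1}^N\log(1-e^{i(\vt-\theta_r)}).
\]
Take distinct points $z_j=e^{i\vt_j}$, $1\le j\le m$, and let $\delta$ be
the minimum of $1$ and the distances $|z_j-z_k|$. We study
\begin{equation}\label{eq:F}
 F_N[V]=\E\bigl[Z_N\,e^{\sum_rV(\theta_r)}\bigr],\qquad
 Z_N=\exp\sum_{j=1}^m\bigl(a_jL_N(\vt_j)+c_j\overline{L_N(\vt_j)}\bigr),
\end{equation}
and we write $F_N=F_N[0]$. The root exponent at $z_j$ is $q_j=a_j+c_j$, and
$a_j-c_j$ measures the jump. If $a=c$, then $Z_N=\prod_j|P_N(z_j)|^{q_j}$.
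The integrable range is
\[
 \cP=\{(a,c)\in\C^m\times\C^m:\ \Re q_j>-1\text{ for all }j\}.
\]
For $m=1$, Morris's integral gives $F_N$ as the product in
\begin{equation}\label{eq:C}
 \mathcal C(a,c)=\lim_{N\to\infty}N^{-ac/b}\prod_{k=0}^{N-1}
 \frac{\Gamma(1+bk)\Gamma(1+bk+a+c)}{\Gamma(1+bk+a)\Gamma(1+bk+c)}.
\end{equation}
By Stirling's formula this limit is holomorphic for $\Re(a+c)>-1$. It is
nonzero if also $\Re a,\Re c>-1$. For general $m$, the Fisher--Hartwig
prediction is $\cA_0N^\lambda\cK$, where
\[
 \cA_0=\prod_j\mathcal C(a_j,c_j),\qquad
 \lambda=\frac1b\sum_ja_jc_j,\qquad
 \cK=\prod_{j\ne k}(1-z_j/z_k)^{-a_jc_k/b}.
\]

Let $\Lambda=\{\ell\in\Z^m:\sum_j\ell_j=0\}$, $|\ell|=\sum_j|\ell_j|$ and
$z^{N\ell}=\prod_jz_j^{N\ell_j}$. Modes $\ell$ always belong to $\Lambda$.
On a function of $(a,c)$, \emph{a superscript $\ell$ means evaluation at
$(a-\ell,c+\ell)$}. Since $Z_N=z^{N\ell}Z_N^\ell$, the prediction has to
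compete with all its translates, whose sizes are governed by
\[
 \cG_N^\ell=z^{N\ell}N^{\lambda^\ell}\cK^\ell.
\]

\begin{mainthm}[The complete expansion at moving points]\label{thm:main}
Let $\beta>0$ and $m\ge1$. For each $r\ge1$ there is a polynomial $\cA_r$
of degree at most $r$ in the variables $w_{jk}=\cot\frac{\vt_j-\vt_k}2$,
with coefficients holomorphic on $\cP$, such that the following holds. Let
$K\subset\cP$ be compact and $D\ge1$. For every sufficiently large $L$
there are $C,R<\infty$ such that
\begin{equation}\label{eq:main}
 \Bigl|F_N-\sum_{|\ell|\le L}\cG_N^\ell\sum_{r=0}^{D-1}N^{-r}\cA_r^\ell\Bigr|
 \le\frac{C}{(N\delta)^{D}}\max_{|\ell|\le L}|\cG_N^\ell|
\end{equation}
for all $(a,c)\in K$ and all configurations with $N\delta\ge R$.
\end{mainthm}

The polynomials are given by a finite recursion in
Section~\ref{sec:expansion}. With $a_*=\sum_ja_j$, $c_*=\sum_jc_j$ and
$\Delta_j=a_jc_j+(1-b)q_j/2$, the first one is
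\begin{equation}\label{eq:A1}
 \cA_1=\frac{\cA_0}{2b^2}\Bigl\{(a_*+c_*)\sum_ja_jc_j+(1-b)a_*c_*
       -i\sum_{j\ne k}(a_j-c_j)\Delta_kw_{jk}\Bigr\}.
\end{equation}
Without jumps, the term $\ell=0$ dominates for all configurations. We then
obtain the sharp form of \cite[Theorem~1]{CMNN}.

\begin{corollary}[Root singularities]\label{cor:roots}
Uniformly for $(q_j)$ in a compact subset of $\{\Re q>-1\}^m$ and for
$N\delta\ge R$,
\[
 \E\prod_j|P_N(z_j)|^{q_j}
 =\cA_0\,N^{\sum_jq_j^2/(2\beta)}\prod_{j<k}|z_j-z_k|^{-q_jq_k/\beta}
 \Bigl(1+O\bigl(N^{-1}+(N\delta)^{-\min\{2,4/\beta\}}\bigr)\Bigr).
\]
For $m=2$, put $\omega=\vt_1-\vt_2\in(0,2\pi)$ and $d=|z_1-z_2|$. As
$Nd\to\infty$, the last factor is
\begin{equation}\label{eq:two}
 1+\frac{\cA_1}{\cA_0N}-\frac{2\Delta_1\Delta_2}{b^3(Nd)^2}
 +2\prod_{j=1}^2\frac{\Gamma((q_j+2)/\beta)}{\Gamma(q_j/\beta)}\,
  \frac{\cos\bigl(N\omega+\frac{q_1+q_2}\beta(\omega-\pi)\bigr)}{(Nd)^{4/\beta}},
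\end{equation}
up to $o(N^{-1}+(Nd)^{-2}+(Nd)^{-4/\beta})$.
\end{corollary}

For $q_1=q_2=\beta$ the three coefficients in \eqref{eq:two} are $\beta+2$,
$-4/\beta$ and $2\Gamma(1+2/\beta)^2$. The error bound is therefore
attained for every $\beta$.

\subsection{Smooth backgrounds and the Forrester--Frankel conjectures}

For $V=\sum_kV_ke^{ik\theta}$, let $V_+$ and $V_-$ be the parts with $k>0$
and $k<0$, and set
\[
 \cE(V)=\frac1b\Bigl\{\sum_{k\ge1}kV_kV_{-k}
          -\sum_j\bigl(a_jV_+(\vt_j)+c_jV_-(\vt_j)\bigr)\Bigr\}.
\]

\begin{mainthm}[Complex backgrounds at moving points]\label{thm:background}
Let $(a,c)$ range over a compact subset of $\cP$, and $V$ over a bounded
subset of $C^\infty(\T;\C)$. For every sufficiently large $L$ there are
$C,R<\infty$ such that, whenever $N\delta\ge R$,
\[
 \Bigl|e^{-NV_0}F_N[V]-\sum_{|\ell|\le L}\cG_N^\ell\cA_0^\ell e^{\cE^\ell(V)}\Bigr|
 \le\frac C{N\delta}\max_{|\ell|\le L}|\cG_N^\ell|.
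\]
\end{mainthm}

Put $\tau_j=\frac12\Re(a_j-c_j)$ and $\|\tau\|=\max_{j,k}(\tau_j-\tau_k)$.
Then $b\,\Re(\lambda-\lambda^\ell)=\sum_j(\ell_j^2-2\ell_j\tau_j)$. At fixed
points the largest terms are thus those which minimize
$\sum_j(\ell_j-\tau_j)^2$. Their sum is the Basor--Tracy formula for
general $\beta$. If $\|\tau\|<1$ and $\ell\ne0$, then
$b\,\Re(\lambda-\lambda^\ell)\ge2(1-\|\tau\|)$, and only one term remains.

\begin{corollary}\label{cor:FF}
For fixed distinct points, $(a,c)\in\cP$ with $\|\tau\|<1$, and
$V\in C^\infty(\T;\C)$,
\[
 F_N[V]=e^{NV_0+\cE(V)}N^\lambda\cK
 \bigl(\cA_0+O(N^{-\min\{1,\,4(1-\|\tau\|)/\beta\}})\bigr).
\]
\end{corollary}

This proves Conjectures~1 and~2 of \cite{FF} for smooth backgrounds and
every real $\beta>0$. In their notation, $a_j$ and $c_j$ are
$\frac\beta2(q_j\mp b_j)$. Conjecture~2 leaves its range of parameters
unspecified. For $\|\tau\|\ge1$ some translate has
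$\Re\lambda^\ell\ge\Re\lambda$, so $\|\tau\|<1$ is the natural range.

\subsection{The main reductions in the proofs}

As in \cite{CMNN}, we pass to orthogonal polynomials and study Fourier
modes $u_n(\ell)$ of their phases under a weight $Y_n$. For complex
exponents, $\E|Y_n|$ can exceed $|\E Y_n|$ by a power of $n$. Comparison
with a positive weight then gives only a crude bound, which is useless when
$n\delta$ grows slowly.

The first new ingredient is an exact differential equation for $u_n$ in the
points $\vt_j$. Combined with the Szeg\H o recursion, it lets us change one
ratio of scales of the configuration while freezing all the others. An
induction over these ratios improves the crude bound to the true order of
magnitude. The second ingredient is rapid decay of $u_n(\ell)$ in $\ell$,
uniformly in the configuration. It makes the average over the last
Verblunsky coefficient harmless for every integrable exponent. Finally, the
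differential equation shows that the terms of \eqref{eq:main} oscillate at
different frequencies in $\vt$, so that each can be computed by averaging.
The only asymptotic result we take from \cite{CMNN} is the value of one
limit for positive weights.

\subsection{Further consequences}

Since the remainder depends only on $N\delta$, the expansion passes to the
microscopic limit. Let $\rho^{(m)}$ be the $m$th correlation function of
the $\mathsf{Sine}_\beta$ process of intensity $1/2\pi$.

\begin{corollary}\label{cor:sine}
For all $\beta>0$ and $m,D\ge2$ there are $L$ and polynomials
$\mathcal Q_\ell$ in the variables $(x_j-x_k)^{-1}$ such that, as
$d=\min_{j<k}|x_j-x_k|\to\infty$,
\[
 (2\pi)^m\rho^{(m)}(x)=\sum_{|\ell|\le L}e^{i\ell\cdot x}\,\mathcal Q_\ell
 \prod_{j<k}|x_j-x_k|^{4\ell_j\ell_k/\beta}+O(d^{-D}).
\]
\end{corollary}

This is the form predicted by Haldane's theory \cite{Hal}, and it answers a
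question of Assiotis \cite[Section~1.1]{Ass}. Another case of
Theorem~\ref{thm:main} is $m=2$ with $a_1=-c_1=-a_2=c_2=\xi/2\pi$. It gives
the characteristic function of the centered number of particles in an arc
for every $\xi$, and so over the full period requested in
\cite[Section~13.1]{CMNN}. For positive weights, Sobolev backgrounds are
treated in Proposition~\ref{prop:rough}.

\subsection{Background and related work}

For $\beta=2$ and fixed points, the leading asymptotics are classical; see
Widom \cite{Wid}, Ehrhardt \cite{Ehr} and Deift, Its and Krasovsky
\cite{DIK}. Expansions over all translates appear in the physics
literature, for instance in \cite{IAC}. Claeys and Krasovsky \cite{CK}
treat two merging singularities. Fahs \cite{Fahs} treats any number of
them, for positive symbols and up to a bounded factor. We do not know an
earlier statement like \eqref{eq:main} for arbitrary clusters and complex
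exponents, even at $\beta=2$.

For general $\beta$ the closest work is \cite{CMNN}. Besides its main
theorem, it covers a small complex neighborhood of the real exponents at
fixed separation, and real analytic backgrounds. Its best rate, for
sufficiently positive exponents, is $(N\delta)^{-\min\{1,4/\beta\}}$, with
a logarithm at $\beta=4$. We use its coupling, its recursion for the modes,
and its idea of transporting the singularities with the particles, which
builds on Johansson's method \cite{Joh}. It also announces an unpublished
companion paper on expansions of $\mathsf{Sine}_\beta$ correlations, which
we have not seen.

Assiotis \cite{Ass} obtained the leading decay of the truncated pair
correlation of $\mathsf{Sine}_\beta$ from a system of differential
equations of Qu and Valk\'o \cite{QV}. His constants agree with
\eqref{eq:two}. He proves Fourier decay for one phase difference by
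Gaussian integration by parts. Section~\ref{sec:decay} does this for all
phases jointly, which needs a different nondegeneracy argument. Our
differential equation was suggested by the compatibility of trigonometric
Knizhnik--Zamolodchikov equations with dynamical difference equations, due
to Tarasov and Varchenko \cite{TV}. We prove it directly.

\paragraph{Organization.}
Sections~\ref{sec:coupling} and~\ref{sec:ode} give the equations in $n$ and
in $\vt$. Sections~\ref{sec:scales} and~\ref{sec:decay} contain the two
uniform estimates. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:expansion}, and Theorem~\ref{thm:background} in
Section~\ref{sec:background}. Section~\ref{sec:questions} states what
remains open.

\section{Coupling with orthogonal polynomials}\label{sec:coupling}

We recall the model and derive a crude bound and a recursion in the degree.
From now on $(a,c)$ lies in a compact set $K\subset\cP$, and
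$\jl=1+|\ell|$. Constants never depend on $n$ or on the points. They do not
depend on $\ell$ when a power of $\jl$ is displayed. The exponent $h$ may
change from line to line and depends only on $\beta,m,K$.

Let $\alpha_1,\alpha_2,\dots$ be independent, where $\alpha_n$ has density
$\frac{bn}\pi(1-|\alpha|^2)^{bn-1}$ on the unit disk. Starting from $Q_1=1$
and $B_1(z)=z$, define
\begin{equation}\label{eq:szego}
 Q_{n+1}=Q_n(1-\alpha_nB_n),\qquad
 B_{n+1}=z\,\frac{B_n-\bar\alpha_n}{1-\alpha_nB_n}.
\end{equation}
Thus $Q_n$ is the reversed orthogonal polynomial $\Phi^*_{n-1}$. It has no
zero in the closed disk, and $B_n=z^n\overline{Q_n}/Q_n$ on the circle.
With $\log Q_n(0)=0$, put
\[
 Y_n=\prod_jQ_n(z_j)^{a_j}\overline{Q_n(z_j)}^{\,c_j},\qquad
 u_n(\ell)=\E\Bigl[Y_n\prod_jB_n(z_j)^{\ell_j}\Bigr]=z^{n\ell}\,\E Y_n^\ell.
\]
Write $\cA_0=\gamma\cD$, where
$\gamma=\prod_j\Gamma(1+q_j)/(\Gamma(1+a_j)\Gamma(1+c_j))$ collects the
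factors $k=0$ in \eqref{eq:C}, and $\cD$ collects the remaining limits. We
use three known facts.

\begin{itemize}
\item[(A)] If $\eta$ is uniform on $\T$ and independent of the $\alpha_n$,
then $Q_N(1-e^{i\eta}B_N)$ has the law of $P_N$, and the logarithms
vanishing at the origin add. See \cite{KN} and
\cite[Proposition~3.1]{CMNN}.
\item[(B)] One has $Q_n(z)=\prod_{r=1}^{n-1}(1-\bar\zeta_rz)$, where the
$\zeta_r$ have density on the polydisk proportional to
$\rho=\prod_{r,s}(1-\zeta_r\bar\zeta_s)^{b-1}\prod_{r<s}|\zeta_r-\zeta_s|^2$
\cite[Theorem~6.1]{KK}.
\item[(C)] If $(a,c)\in\cP$ and $c=\bar a$, then
$n^{-\lambda}\E Y_n\to\cD\cK$, locally uniformly over distinct points
\cite[Theorem~11.6]{CMNN}.
\end{itemize}

\begin{lemma}\label{lem:time}
Each $u_n(\ell)$ is holomorphic on $\cP$, and jointly continuous in the
exponents and the distinct points. If $n\delta\ge1$, then $\E|Y_n|\le Cn^h$
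and, for every $D\ge1$,
\begin{equation}\label{eq:time}
 z^{-\ell}u_{n+1}(\ell)=\sum_{d=0}^{D-1}\frac{d!}{(bn+1)\cdots(bn+d)}
 \sum_{r,s}\prod_j\binom{a_j^\ell}{r_j}\binom{c_j^\ell}{s_j}\,u_n(\ell+r-s)
 +O(\jl^{2D}n^{h-D}).
\end{equation}
The inner sum is over $r,s\in\Z_{\ge0}^m$ with $|r|=|s|=d$.
\end{lemma}

\begin{proof}
We treat bounded $n$ directly and large $n$ by Taylor's formula. For fixed
$n$ we have $|\Im\log Q_n|\le n\pi/2$. Jensen's inequality in $\eta$, fact
(A), and a constant bound on the Vandermonde factor give
\[
 \E|Y_n|\le C_n\E\prod_j|P_n(z_j)|^{\Re q_j}
 \le C_n\Bigl(\int\prod_j|z_j-e^{i\theta}|^{\Re q_j}\sigma(d\theta)\Bigr)^n
 \le C_n\delta^{-mn}.
\]
The same holds for $|Y_n|^p$ with some $p>1$. This gives holomorphy and
continuity.

By \eqref{eq:szego}, one step multiplies the integrand of $u_n(\ell)$ by
$z^\ell\mathsf m(\alpha_n)$, where
\[
 \mathsf m(\alpha)=\prod_j(1-\alpha B_n(z_j))^{a_j^\ell}
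                     (1-\bar\alpha\overline{B_n(z_j)})^{c_j^\ell}.
\]
The modulus of $\mathsf m$ does not depend on $\ell$ and is at most
$C(1-|\alpha|)^{-m}$. Its derivatives of order $2D$ are therefore bounded by
$C\jl^{2D}(1-|\alpha|)^{-m-2D}$. For $n$ large in terms of $D$, a beta
integral gives $\E|\alpha_n|^{2D}(1-|\alpha_n|)^{-m-2D}\le Cn^{-D}$. In the
Taylor polynomial only the monomials $|\alpha_n|^{2d}$ have nonzero mean,
and their means are the fractions in \eqref{eq:time}.

The case $D=1$, applied to $|\mathsf m|$, gives
$\E|Y_{n+1}|\le(1+C/n)\E|Y_n|$ beyond a fixed index. As $\delta^{-1}\le n$,
we get $\E|Y_n|\le Cn^h$, and \eqref{eq:time} follows for large $n$. For
bounded $n$ it is trivial.
\end{proof}

\section{A differential equation in the prescribed points}\label{sec:ode}

The same modes satisfy a closed system in $\vt$ at each fixed degree. Write
$\partial_j=\partial/\partial\vt_j$, let $e_j$ be the coordinate vectors,
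and put
\[
 \Omega_{jk}u(\ell)=a_j^\ell c_k^\ell\,
 \frac{(z_j/z_k)u(\ell)-u(\ell+e_j-e_k)}{1-z_j/z_k}.
\]

\begin{proposition}\label{prop:KZ}
For $n\ge1$ and $(a,c)\in\cP$, the modes are smooth functions of the
distinct points, and
\begin{equation}\label{eq:KZ}
 (\partial_j-in\ell_j)u_n(\ell)
 =\frac ib\sum_{k\ne j}(\Omega_{jk}-\Omega_{kj})u_n(\ell).
\end{equation}
\end{proposition}

\begin{proof}
We integrate by parts in the zeros and sum by Lagrange interpolation. By
shifting the exponents we may take $\ell=0$. We may also assume
$\Re q_k\ge2$ for all $k$. Indeed, the integrated form of \eqref{eq:KZ}
extends to $\cP$ by holomorphy, and smoothness then follows by iteration.
The case $n=1$ is immediate.

Drop the index $n$ and put
\[
 \Phi(z)=\prod_r(z-\zeta_r),\qquad
 l_r(z)=\prod_{s\ne r}\frac{z-\zeta_s}{\zeta_r-\zeta_s},
\]
so that $B=z\Phi/Q$. The coefficients of $Q$ depend only on the
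$\bar\zeta_s$, and
$\rho=\prod_rQ(\zeta_r)^{b-1}\prod_{r<s}|\zeta_r-\zeta_s|^2$. The product of
$l_r(z)$ with the Vandermonde determinant of the $\zeta_s$ does not depend
on $\zeta_r$. Hence, for $z=z_j$,
\begin{equation}\label{eq:div}
 \frac\partial{\partial\zeta_r}\Bigl[\rho\,l_r(z)Q(\zeta_r)\frac{Y}{Q(z)}\Bigr]
 =\rho\,l_r(z)\frac{Y}{Q(z)}
 \Bigl(bQ'(\zeta_r)-\sum_kc_k\frac{Q(\zeta_r)}{z_k-\zeta_r}\Bigr).
\end{equation}
Since $|Y|\le C_n\prod_k|Q(z_k)|^2$, the right side is at most
$C_n\rho|l_r(z)|$ in modulus. The inequality
$|\zeta-\zeta'|\le|1-\zeta\bar\zeta'|$ bounds this by
\[
 C_n\prod_s(1-|\zeta_s|^2)^{b-1}\prod_{s\ne r}|1-\zeta_r\bar\zeta_s|^{-1},
\]
which is integrable because $b>0$. As a function of $\zeta_r$, the bracket
in \eqref{eq:div} vanishes at the boundary like $(1-|\zeta_r|^2)^b$. So
\eqref{eq:div} has integral zero.

Interpolation of polynomials of degree at most $n-2$ gives
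\[
 \sum_rl_r(z)Q'(\zeta_r)=Q'(z),\qquad
 \sum_rl_r(z)\frac{Q(\zeta_r)}{x-\zeta_r}
 =\frac{Q(z)-Q(x)\Phi(z)/\Phi(x)}{x-z}.
\]
Summing \eqref{eq:div} over $r$, we obtain
\[
 b\,\E\Bigl[Y\frac{z_jQ'(z_j)}{Q(z_j)}\Bigr]
 =\sum_{k\ne j}c_k\E\Bigl[Y\frac{z_j/z_k-B(z_j)/B(z_k)}{1-z_j/z_k}\Bigr]
  +c_j\E\Bigl[Y\Bigl(\frac{z_jB'(z_j)}{B(z_j)}-1\Bigr)\Bigr].
\]
The last parenthesis is real, since $|B|=1$ on the circle. Conjugating and
replacing $(a,c)$ by $(\bar c,\bar a)$ gives a second identity, with $a_k$
in place of $c_k$ and all factors other than $Y$ conjugated. Finally,
\[
 \partial_jY=iY\Bigl(a_j\frac{z_jQ'(z_j)}{Q(z_j)}
               -c_j\overline{z_jQ'(z_j)/Q(z_j)}\Bigr).
\]
The two terms containing $B'$ both have coefficient $a_jc_j$ and cancel.
What remains is \eqref{eq:KZ}.
\end{proof}

\section{A bound at all scales}\label{sec:scales}

We now remove the polynomial loss from Lemma~\ref{lem:time}. Put
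$\cM_n=\max_{|\ell|\le L_0}|\cG_n^\ell|$, where $L_0$ is fixed in
Lemma~\ref{lem:max} below.

\begin{proposition}\label{prop:bound}
There are $M,C,R$ such that $|u_n(\ell)|\le C\jl^M\cM_n$ for all $\ell$,
whenever $n\delta\ge R$.
\end{proposition}

We first embed the configuration in a family parametrized by ratios of
scales. We then estimate the effect of changing one ratio, and iterate.

\subsection{Scale coordinates}

Cut the circle at a largest gap between the points, and let
$d_1\le\dots\le d_{m-1}$ be the other gaps. Put
$\bar d_i=\max\{d_i,m^{-2}\}$. For $x\in[0,\infty)^m$, let $\vt(x)$ be the
configuration with the same order and the same first point, whose gaps are
\[
 \bar d_i\,e^{-(x_{i+1}+\dots+x_m)},\qquad1\le i<m.
\]
Its total length is at most $2\pi-1/m$, so chords are comparable to
distances on the line. Put $n(x)=\nu e^{x_1+\dots+x_m}$, where $\nu=\nu(m)$
is so large that $\lfloor n(x)\rfloor\delta(\vt(x))\ge1$ for all $x$. If
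$n\delta\ge2\pi\nu$, the given pair $(n,\vt)$ equals $(n(x),\vt(x))$ for
some $x$, and then $e^{x_1}\asymp n\delta$.

Let $\pi_i$ be the partition of the points into blocks connected by the
gaps numbered $1,\dots,i-1$. Thus $\pi_1$ consists of singletons, and
$\pi_m$ has one block. Increasing $x_i$ raises the degree and shrinks each
block of $\pi_i$ in proportion, while the gaps between blocks stay fixed.
A subscript $I$ denotes the sum of coordinates over a block $I$. Define
\[
 \lambda_i^\ell=\frac1b\sum_{I\in\pi_i}a_I^\ell c_I^\ell,\qquad
 \Xi(x)=\sup_{\ell\in\Lambda}\sum_ix_i\Re\lambda_i^\ell.
\]
Completing squares gives
\begin{equation}\label{eq:square}
 \Re(\lambda_i-\lambda_i^\ell)
 =\frac1b\sum_{I\in\pi_i}\bigl\{(\ell_I-\tau_I)^2-\tau_I^2\bigr\}.
\end{equation}
In particular $\Re\lambda_i^\ell\le C$ for all $\ell$. At the state $x$,
$-\log|z_j-z_k|$ is, up to a bounded error, the sum of those $x_i$ for
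which $j$ and $k$ share a block of $\pi_i$. So for each fixed $\ell$,
\begin{equation}\label{eq:tropical}
 |\cG_n^\ell|\asymp\exp\sum_ix_i\Re\lambda_i^\ell.
\end{equation}

\begin{lemma}\label{lem:max}
There is $L_0$ such that the supremum defining $\Xi(x)$ is always attained
with $|\ell|\le L_0$. Hence $\Xi$ is homogeneous and Lipschitz,
$\cM_n\asymp e^{\Xi(x)}$, and $|\log\cM_n|\le h\log n+C$.
\end{lemma}

\begin{proof}
By continuity we may assume that all $x_i>0$. A maximizer $\ell$ then
exists. Put $\xi=\ell-\tau$. The blocks of all the partitions form a binary
tree. Suppose two siblings satisfy $\xi_I\ge m$ and $\xi_{I'}\le-m$. We can
descend from $I$ to a leaf $j$ through blocks with $\xi_J\ge|J|$, and from
$I'$ to a leaf $k$ through blocks with $\xi_J\le-|J|$. Replacing $\ell$ by
$\ell-e_j+e_k$ decreases $\xi_J^2$ along both chains and changes no other
block. By \eqref{eq:square} this contradicts maximality. So $|\xi_I|$
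exceeds its value at the parent of $I$ by at most $m$. At the root,
$\xi_I=-\sum_j\tau_j$ is bounded.
\end{proof}

\subsection{Changing one scale}

Let $G(x;\ell)=\E Y^\ell_{\lfloor n(x)\rfloor}$, evaluated at $\vt(x)$.

\begin{lemma}\label{lem:step}
For every $D$ there are $r,C$ such that, for all $x,i,\ell$ and
$0\le\theta\le1$,
\[
 \bigl|G(x+\theta e_i;\ell)-e^{\theta\lambda_i^\ell}G(x;\ell)\bigr|
 \le Ce^{-x_i}\jl^r\bigl(G^*+n(x)^{-D}\bigr).
\]
Here $G^*$ is the supremum of $|G(x+\theta'e_i;\ell')|$ over
$0\le\theta'\le\theta$ and $|\ell'-\ell|\le r$.
\end{lemma}

\begin{proof}
The couplings within a block cancel between the two equations, and the
couplings between blocks oscillate. Put $n=n(x)$, $\epsilon=e^{-x_i}$ and
$\varrho=e^{-(x_{i+1}+\dots+x_m)}$, so that $(n\varrho)^{-1}\le\epsilon$.
Parametrize the segment by the real degree $s\in[n,e^\theta n]$, and write
$g_s$ for $G$. Then
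\[
 \vt_j(s)=\Theta_j+y_j/s,\qquad|y_j|\le C\epsilon n\varrho,
\]
with $\Theta_j$ constant on the blocks of $\pi_i$. Write $j\sim k$ within a
block. For $j\not\sim k$, both $|z_j-z_k|$ and
$|e^{i\Theta_j}-e^{i\Theta_k}|$ are at least $\varrho/C$. Let $\cO$ denote
any quantity bounded by $C\jl^r(G^*+n^{-D})$, where $r$ may increase a
finite number of times.

For an integer $l$ and $s\in(l,l+1)$, equation \eqref{eq:KZ} reads
\[
 \dot g_s(\ell)=\frac1b\sum_{j\ne k}\frac{i(\dot\vt_j-\dot\vt_k)}{1-z_j/z_k}\,
 a_j^\ell c_k^\ell
 \bigl[(z_j/z_k)g_s(\ell)-(z_j/z_k)^lg_s(\ell+e_j-e_k)\bigr].
\]
If $j\sim k$, then $\dot\vt_j-\dot\vt_k=-(\vt_j-\vt_k)/s$ and
$|\vt_j-\vt_k|\le C\epsilon$, so the fraction is $(1+O(\epsilon))/l$. If
$j\not\sim k$, it is $O(\epsilon/n)$. At $s=l+1$, by \eqref{eq:time},
$g_s(\ell)$ jumps by
\[
 \frac1{bl}\sum_{j,k}a_j^\ell c_k^\ell(z_j/z_k)^lg_{s-}(\ell+e_j-e_k)+\cO/n^2.
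\]
Thus $g$ varies by $\cO/n$ on each unit interval. On that interval we also
have $(z_j/z_k)^l=e^{il(\Theta_j-\Theta_k)+i(y_j-y_k)}+O(\epsilon)$. Adding
the two contributions gives
\[
 g_{l+1}(\ell)=\Bigl(1+\frac1l\Bigr)^{\lambda_i^\ell}g_l(\ell)
 +\frac1{bl}\sum_{j\not\sim k}a_j^\ell c_k^\ell\,
   e^{il(\Theta_j-\Theta_k)+i(y_j-y_k)}g_l(\ell+e_j-e_k)
 +\frac{\epsilon\,\cO}n.
\]
Here we replaced $1+\lambda_i^\ell/l$ by the power at a cost
$O(\jl^4/l^2)$, which is valid for all $\ell$ since
$\Re\lambda_i^\ell\le C$.

Solve this recursion by variation of constants. The weights
$(s/(l+1))^{\lambda_i^\ell}$ are bounded and have total variation
$O(\jl^2)$ in $l$. So the coefficient of $e^{il(\Theta_j-\Theta_k)}$ has
size and total variation $\cO/n$. The partial sums of this exponential are
$O(1/\varrho)$. Summation by parts bounds the middle terms by
$\cO/(n\varrho)$, which is $\epsilon\,\cO$. The last terms, and the
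incomplete unit intervals at both ends, also contribute $\epsilon\,\cO$.
\end{proof}

\subsection{Proof of the bound}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
We eliminate the loss one coordinate at a time, starting with the largest.
Put
\[
 X_M(x)=1+e^{-\Xi(x)}\sup_\ell\jl^{-M}|G(x;\ell)|.
\]
Let $x_{(1)}\le\dots\le x_{(m)}$ be the ordered coordinates, and let
$x_{(0)}=0$. Consider the statement
\[
 (P_i)\qquad X_M(x)\le Ce^{hx_{(i)}}\quad\text{for some $M,h,C$ and all $x$}.
\]
Lemma~\ref{lem:time} gives $(P_m)$, and the proposition follows from
$(P_0)$.

Assume $(P_i)$ and fix $x$. Write $x=x'+x''$, where $x'$ retains the $i-1$
smallest coordinates and $x''$ retains the others. Let $A$ denote any
quantity of the form $Ce^{Cx_{(i-1)}}$. By Lemma~\ref{lem:time},
$X_M(x')\le A$.

We go from $x'$ to $x$ by moves parallel to the axes. For each $j$ in the
support of $x''$ and each integer $0\le y<x_j$, one move raises the $j$th
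coordinate from $y$ to $\min\{y+1,x_j\}$. Give this move the time
$t=y/x_j$, and perform the moves in order of time. Let $t_s,y_s$ be the
data of the $s$th move, and let $X_M^s$ be the supremum of $X_M$ along it.
Then
\[
 y_s\ge t_sx_{(i)},\qquad\sum_se^{-y_s/2}\le C.
\]
During the $s$th move the path is within bounded distance of $x'+t_sx''$.
By Lemma~\ref{lem:max}, $\Xi$ equals $t_s\Xi(x'')+O(1+x_{(i-1)})$ there.
Likewise, the product of the factors $e^{\theta\lambda_j^\ell}$ of
Lemma~\ref{lem:step} between the moves $s'$ and $s$ has modulus at most
$Ce^{(t_s-t_{s'})\Xi(x'')}$, for every $\ell$. Iterate that lemma, with $D$
so large that $n(\cdot)^{-D}\le Ce^{\Xi(\cdot)}$. We get, for every $M$,
\begin{equation}\label{eq:volterra}
 X_{M+r}^s\le A\Bigl(1+\sum_{s'\le s}e^{-y_{s'}}X_M^{s'}\Bigr).
\end{equation}

Along the $s$th move, $i$ coordinates are at most
$x_{(i-1)}+t_sx_{(i)}+1$. So $(P_i)$ gives $X_M^s\le Ae^{ht_sx_{(i)}}$.
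Inserting this in \eqref{eq:volterra} gives the same bound with $M+r$ in
place of $M$ and $(h-\frac12)_+$ in place of $h$. After $\lceil2h\rceil$
rounds the exponent is zero, which proves $(P_{i-1})$.
\end{proof}

Modes with a large total on some block are smaller still.

\begin{lemma}\label{lem:large}
For every $D$ there are $L,M,C$ such that, for all $x$ and $i$,
\[
 |G(x;\ell)|\le C\jl^Me^{-Dx_i}e^{\Xi(x)}
 \qquad\text{if }\max_{I\in\pi_i}|\ell_I|>L.
\]
\end{lemma}

\begin{proof}
Vary $s=x_i$ from zero with the other coordinates fixed, and let $\Xi_0$ be
the value of $\Xi$ at $s=0$. As $|\Xi-\Xi_0|\le hs$, it suffices to prove
the bound $C\jl^Me^{\Xi_0-Ds}$ for every $D$. For $D=-h$ it follows from
$(P_0)$. Assume it for $D$. Enlarge $L$ so that it applies to all $\ell'$
in Lemma~\ref{lem:step}, and so that $\Re\lambda_i^\ell\le-D-2$, using
\eqref{eq:square}. That lemma, with a large enough power of $n$, gives
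\[
 |G(s+\theta;\ell)|\le e^{-(D+2)\theta}|G(s;\ell)|+C\jl^{M+r}e^{\Xi_0-(D+1)s}.
\]
Iteration proves the bound for $D+1$.
\end{proof}

\section{Decay of the modes and the last coefficient}\label{sec:decay}

We turn the polynomial growth in $\ell$ into rapid decay. The transfer to
the characteristic polynomial is then immediate.

\begin{proposition}\label{prop:decay}
For every $M\ge0$ there are $C,R$ such that, if $n\delta\ge R$,
\begin{equation}\label{eq:transfer}
 \sum_\ell\jl^M|u_n(\ell)|\le C\cM_n,\qquad
 F_n=\sum_\ell\gamma^\ell u_n(\ell).
\end{equation}
For every $D$ there is $L$ such that, for every $M$ and $i$ and for
$n\delta$ large enough, the part of the first sum with
$\max_{I\in\pi_i}|\ell_I|>L$ is $O(e^{-Dx_i}\cM_n)$.
\end{proposition}

Write $B_k(z_j)=e^{i\psi_{k,j}}$. By \eqref{eq:szego} the phase vectors
$\psi_k$ form a Markov chain. With $n'=\lceil n/2\rceil$, put
\[
 U_\ell(\psi^0)=\E\bigl[(Y_n/Y_{n'})e^{i\ell\cdot\psi_n}\mid\psi_{n'}=\psi^0\bigr].
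\]

\begin{lemma}\label{lem:kernel}
For every $M$, one has $\|U_\ell\|_{C^M(\T^m)}\le C\jl^{-M}$ if
$n\delta\ge1$ and $n$ is large enough.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Rotating all the coefficients shows that $U_\ell$ is invariant under a
common shift of the phases. Hence
$u_n(\ell)=\sum_{\ell'\in\Lambda}\widehat U_\ell(\ell')u_{n'}(\ell')$.
Proposition~\ref{prop:bound}, Lemma~\ref{lem:kernel} and
$\cM_{n'}\asymp\cM_n$ give the first bound. The last assertion follows by
taking the geometric mean with Lemma~\ref{lem:large}.

Let $\mathsf h_j(t)=(1-e^{it})^{a_j}(1-e^{-it})^{c_j}$. This function is
integrable, and the beta integral gives its Fourier coefficients
\[
 \widehat{\mathsf h}_j(k)
 =\frac{(-1)^k\Gamma(1+q_j)}{\Gamma(1+a_j-k)\Gamma(1+c_j+k)}.
\]
So $\gamma^\ell=\prod_j\widehat{\mathsf h}_j(\ell_j)$ on $\Lambda$, and these
numbers are bounded. By (A),
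$F_n=\E[Y_n\prod_j\mathsf h_j(\eta+\psi_{n,j})]$. The image of the complex
measure $Y_n\,d\Prob$ under $(\eta+\psi_{n,j})_j$ has density
$\sum_\ell u_n(\ell)e^{-i\ell\cdot\psi}$, a uniformly convergent series.
Integrating it against $\prod_j\mathsf h_j(\psi_j)$ proves the identity.
\end{proof}

\subsection{Gaussian coordinates}

Let $\mathsf g_k$ be independent standard complex Gaussians, and put
$\omega_k=\mathsf g_k/\sqrt{bk}$. We may take $\alpha_k=\alpha(\omega_k)$,
where
\[
 \alpha(\omega)=\frac\omega{|\omega|}\bigl(1-e^{-|\omega|^2}\bigr)^{1/2}.
\]
This map is smooth with bounded derivatives. Its radial and tangential
derivatives are at least $e^{-|\omega|^2}=1-|\alpha|^2$. We write $\nabla$
for the gradient in the Gaussian variables, and measure tensors in the
Hilbert--Schmidt norm.

Consider a block of indices $k_0\le k<k_0+T$ inside $[n',n)$, and put
$\kappa=T/n$. Start the chain at $k_0$ from a deterministic vector
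$\psi^0$. With
$H_{k,j}=\sum_{l=k_0}^{k-1}\log(1-\alpha_le^{i\psi_{l,j}})$, we have
\[
 \psi_{k,j}=\psi_j^0+(k-k_0)\vt_j-2\Im H_{k,j},\qquad
 J_{k,j}:=\frac{\partial\psi_{k,j}}{\partial\psi_j^0}
 =\exp\Bigl(-\sum_{l=k_0}^{k-1}|\omega_l|^2-2\Re H_{k,j}\Bigr).
\]
Let $J^*=\max_{k,j}\max\{J_{k,j},J_{k,j}^{-1}\}$. For $\xi\in\R^m$, put
\[
 S_k(\xi)=\sum_j\xi_jJ_{k,j}^{-1}(e^{i\psi_{k,j}}-\bar\alpha_k).
\]

\begin{lemma}\label{lem:sobolev}
Fix $p\ge2$ and $s,s'\ge0$. For large $n$, uniformly in the block, the
points, $\psi^0$ and unit vectors $\xi$, the variables $\max_ke^{|H_{k,j}|}$
and $J^*$ are bounded in $L^p$, and
\[
 \|\nabla^s\partial_{\psi^0}^{s'}H_{k,j}\|_p\le C\kappa^{s/2},\qquad
 \|\nabla^sS_k(\xi)\|_p\le C\kappa^{s/2}.
\]
\end{lemma}

\begin{proof}
The increments of $H_{k,j}$ are values of
$f(\omega,\psi)=\log(1-\alpha(\omega)e^{i\psi})$. All derivatives of $f$
are $O(e^{C|\omega|^2})$. The functions $\partial_\psi^lf$, $l\ge0$, vanish
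at $\omega=0$ and have mean zero over $\arg\omega$. So each fixed real
exponential moment of $\Re f$ or $\Im f$ is $1+O(1/n)$. Doob's inequality
gives the first assertion and the case $s=s'=0$.

Argue by induction on $s+s'$, for all $p$. Let $\mathsf T_k$ be the tensor
of derivatives of $H_{k,j}$, and split its increment by the chain rule. The
entries with no derivative in $\mathsf g_k$ are martingale differences. By
induction and H\"older's inequality their $L^p$ norm is at most
$Cn^{-1/2}(\|\mathsf T_k\|_p+\kappa^{s/2})$. The entries with $l\ge1$
derivatives in $\mathsf g_k$ have norm at most
$Cn^{-l/2}\kappa^{(s-l)/2}\le Cn^{-1/2}\kappa^{(s-1)/2}$. For different $k$
these last entries occupy disjoint positions in the tensor, so their
squares add. Burkholder's inequality in Hilbert space yields
\[
 \|\mathsf T_k\|_p^2\le C\kappa^s+\frac Cn\sum_{l<k}\|\mathsf T_l\|_p^2,
\]
and Gronwall's lemma closes the induction. For $s\ge1$, the derivatives
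$\nabla^s\alpha_k$ and $\nabla^s\sum_l|\omega_l|^2$ are also
$O(\kappa^{s/2})$ in $L^p$. The product rule gives the bound for $S_k$.
\end{proof}

\subsection{Nondegeneracy of the phases}

For the full block $[n',n)$, put $\Sigma(\xi)=n^{-1}\sum_k|S_k(\xi)|^2$.

\begin{lemma}\label{lem:nondeg}
For every $p$, one has $\E(\min_{|\xi|=1}\Sigma(\xi))^{-p}\le C$ if
$n\delta\ge1$ and $n$ is large enough.
\end{lemma}

\begin{proof}
We show that one block contributes to $\Sigma$ with fair probability, and
then use many blocks. Take first a block of length $T\ge2m$ and a unit
vector $\xi$. Put $s_k=\sum_j\xi_je^{i\psi_j^0}z_j^{k-k_0}$. We claim that
\begin{equation}\label{eq:turan}
 \frac1T\sum_k|s_k|^2\ge C^{-1}\kappa^{2m-2}.
\end{equation}
Choose $j$ with $|\xi_j|\ge m^{-1/2}$. For $l\ne j$, choose an integer
$1\le t_l\le T/2m$ with
$|z_j^{t_l}-z_l^{t_l}|\ge C^{-1}\min\{1,T\delta\}\ge\kappa/C$. The
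operators $s_k\mapsto s_{k+t_l}-z_l^{t_l}s_k$ have norm at most two. Their
product leaves only the $j$th exponential, multiplied by
$\prod_l(z_j^{t_l}-z_l^{t_l})$, on the first half of the block. This proves
\eqref{eq:turan}.

Omitting $j$, the recursion gives
\begin{equation}\label{eq:adjoint}
 \frac{e^{i\psi_{k+1}}}{J_{k+1}}
 =z\,\frac{e^{i\psi_k}-2\bar\alpha_k+\bar\alpha_k^2e^{-i\psi_k}}{(1-|\alpha_k|^2)J_k},
 \qquad
 \frac1{J_{k+1}}=\frac{1+|\alpha_k|^2-2\Re(\alpha_ke^{i\psi_k})}{(1-|\alpha_k|^2)J_k}.
\end{equation}
Hence $\E S_k=s_k\prod_{k_0\le l<k}\E(1-|\alpha_l|^2)^{-1}$, and
$\|S_k\|_2\ge|s_k|$. Iterate the Gaussian Poincar\'e inequality in $L^4$,
and use $|\E\nabla^sS_k|\le C_s\|S_k\|_2$. With Lemma~\ref{lem:sobolev}
this gives
\[
 \|S_k\|_4\le C(\|S_k\|_2+\|\nabla^{2m}S_k\|_4)\le C(\|S_k\|_2+\kappa^m).
\]
Let $W=n^{-1}\sum_k|S_k|^2$, summed over the block. By \eqref{eq:turan},
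$\E W\ge\kappa^{2m-1}/C$ and $\|W\|_2\le C\,\E W$. The Paley--Zygmund
inequality gives
\begin{equation}\label{eq:PZ}
 \Prob(W\ge\kappa^{2m-1}/C)\ge1/C.
\end{equation}

For very small values we take $T=2m$. By \eqref{eq:turan}, some $k$ has
$|s_k|\ge n^{1-m}/C$. By \eqref{eq:adjoint},
$S_k\prod_{k_0\le l<k}(1-|\alpha_l|^2)$ is a polynomial of degree at most
$4m$ in the real coordinates of the $2m$ coefficients, with value $s_k$ at
zero. These coefficients have joint density at most $Cn^{2m}$. On a fixed
convex body, a polynomial of degree $d$ is smaller than $\epsilon$ times
its maximum on a set of volume $O(\epsilon^{1/d})$ \cite{CW}. Therefore
\begin{equation}\label{eq:remez}
 \Prob(W\le\epsilon)\le Cn^{2m+1}\epsilon^{1/8m}.
\end{equation}

Return to the full block and divide it into smaller ones. On the block
starting at $k_0$, $S_k(\xi)$ is the corresponding quantity for the vector
$(\xi_j/J_{k_0,j})_j$. This vector is known at time $k_0$ and has norm at
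least $1/J^*$. So $(J^*)^2\Sigma(\xi)\le\epsilon$ forces $W\le\epsilon$ in
every block, for the normalized vector. Let $A=16m(2m+2)$. If
$\epsilon\le n^{-A}$, the bound in \eqref{eq:remez} is at most
$\epsilon^{1/16m}$, and we use $\lceil16mp\rceil$ blocks of length $2m$. If
$\epsilon>n^{-A}$ is small, we apply \eqref{eq:PZ} to blocks of length
$\lceil\epsilon^{1/2A}n\rceil$. There are at least $\epsilon^{-1/2A}/8$ of
them. In both cases the Markov property gives
\[
 \Prob\bigl((J^*)^2\Sigma(\xi)\le\epsilon\bigr)\le C_p\epsilon^p.
\]
Finally, $\Sigma^{1/2}$ is Lipschitz in $\xi$ with constant $CJ^*$. A net
of mesh $\epsilon^3$ on the unit sphere gives
\[
 \Prob(\min\Sigma\le\epsilon^4)\le\Prob(J^*>1/\epsilon)+C\epsilon^{2p-3m}.
\]
As $p$ is arbitrary, the lemma follows from Lemma~\ref{lem:sobolev}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
For $\ell=0$ use Lemma~\ref{lem:sobolev}. Otherwise write $\ell=t\xi$ with
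$\xi$ a Euclidean unit vector, and put $X=\xi\cdot\psi_n$. Differentiating
the recursion with respect to $\alpha_k$ gives
\[
 dX=\frac2{1-|\alpha_k|^2}\,\Im\bigl[S_k(\xi')\,d\alpha_k\bigr],\qquad
 \xi_j'=\xi_jJ_{n,j}.
\]
Hence $|\nabla X|^2\ge C^{-1}(J^*)^{-2}\min\Sigma$. So $|\nabla X|^{-1}$ is
bounded in any prescribed $L^p$ for large $n$.

We have $Y_n/Y_{n'}=\exp\sum_j(a_jH_{n,j}+c_j\overline{H_{n,j}})$. By
Lemma~\ref{lem:sobolev}, a derivative of $U_\ell$ of order at most $M$ has
the form $\E[Ge^{itX}]$, where any prescribed Gaussian Sobolev norm of $G$
is $O(t^M)$. Let $\nabla^*$ be the Gaussian divergence. Then
\[
 \E[Ge^{itX}]=\frac1{it}\,\E\bigl[e^{itX}\nabla^*(G\,\nabla X/|\nabla X|^2)\bigr].
\]
By Meyer's inequalities, $\nabla^*$ maps $W^{s+1,p}$ to $W^{s,p}$ with a
norm independent of the dimension \cite[Sections~1.5 and~2.1]{Nua}.
Applying the identity $2M$ times proves the lemma.
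\end{proof}

\section{The expansion and its coefficients}\label{sec:expansion}

We construct a formal solution of the two equations and show that it
describes averages in $\vt$. Fourier inversion then removes the averaging.
Throughout this section $t=n\delta$ is large.

\subsection{The formal solution}

Put $f_n(\ell)=u_n(\ell)/\cG_n^0$. Equation \eqref{eq:KZ} becomes
\begin{equation}\label{eq:f1}
 in\ell_jf_n(\ell)=(\partial_j+\mathsf H_j)f_n(\ell),\qquad
 \mathsf H_j=\partial_j\log\cK-\frac ib\sum_{k\ne j}(\Omega_{jk}-\Omega_{kj}).
\end{equation}
The operator $\mathsf H_j$ shifts modes by at most two, and its
coefficients are affine in the $w_{jk}$. In \eqref{eq:time} at $\ell=0$,
the diagonal term of order $1/n$ cancels against $(1+1/n)^{-\lambda}$. So
for every $D'$,
\begin{equation}\label{eq:f2}
 f_{n+1}(0)-f_n(0)=\frac1{bn}\sum_{j\ne k}a_jc_kf_n(e_j-e_k)
 +\sum_{r=2}^{D'}n^{-r}\mathsf S_rf_n+O(n^{h-D'}).
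\end{equation}
Each $\mathsf S_rf$ is a finite combination of the values $f(\ell)$, with
coefficients polynomial in $(a,c)$ and independent of $\vt$.

Define a formal series $\sum_{r\ge0}n^{-r}\phi_r(\ell)$, with
$\phi_0=\mathbf 1_{\{\ell=0\}}$, as follows. For $\ell\ne0$ impose
\eqref{eq:f1} with the first $j$ such that $\ell_j\ne0$, that is,
\[
 \phi_r(\ell)=(i\ell_j)^{-1}(\partial_j+\mathsf H_j)\phi_{r-1}(\ell).
\]
Then impose \eqref{eq:f2} at order $n^{-r-1}$, which expresses $-r\phi_r(0)$
through quantities already defined. By induction, $\phi_r(\ell)$ is a
polynomial of degree at most $r$ in the $w_{jk}$, with coefficients
polynomial in $(a,c)$. It vanishes for $|\ell|>2r$. We set
\begin{equation}\label{eq:Ar}
 \cA_r=\cD\sum_\ell\gamma^\ell\phi_r(\ell).
\end{equation}

\subsection{Averages in the prescribed points}

Fix a configuration $\vt^0$ with separation $\delta$. Write
$\vt=\vt^0+\delta y$, with $y$ in the cube $(-\frac14,\frac14)^m$. On this
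cube all chords change by bounded factors, and every $y$-derivative of
$\delta w_{jk}$ is bounded. Let $[f]_s$ be the supremum of
$|\int\chi f\,dy|$ over smooth $\chi$ with compact support in the cube and
$\|\chi\|_{C^s}\le1$. Then
\[
 [\delta\partial_jf]_{s+1}\le C[f]_s,\qquad[\delta w_{jk}f]_s\le C_s[f]_s.
\]
Put $E=\cM_{1/\delta}/|\cG_{1/\delta}^0|\ge1$, evaluated at $\vt^0$. Since
$|\cG_n^\ell|=t^{\Re\lambda^\ell}|\cG^\ell_{1/\delta}|$,
Proposition~\ref{prop:bound} provides an integer $h$ such that
\begin{equation}\label{eq:E}
 |f_n(\ell)|\le C_\ell Et^h,\qquad E|\cG_n^0|\le Ct^h\cM_n.
\end{equation}

\begin{lemma}\label{lem:weak}
Let $\rho_n^D=f_n-\cD\sum_{0\le r<D}n^{-r}\phi_r$. For each $\ell$ and each
integer $D\ge-h$,
\[
 [\rho_n^D(\ell)]_{D+h}\le CEt^{1/2-D}.
\]
\end{lemma}

\begin{proof}
The case $D=-h$ is \eqref{eq:E}. Assume the bound for $D$. For $\ell\ne0$,
\eqref{eq:f1} gives
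$\rho_n^{D+1}(\ell)=(in\ell_j)^{-1}(\partial_j+\mathsf H_j)\rho_n^D(\ell)$,
and this gains a factor $1/t$ at the cost of one derivative.

For $\ell=0$, subtract the formal solution from \eqref{eq:f2}, with $D'$
large. The first sum then involves $\rho_n^{D+1}$ at nonzero modes, and the
second involves $n^{-r}\rho_n^D$ with $r\ge2$. The remaining terms are
$O(n^{-2}t^{-D})$. As $t\le n$,
\[
 [\rho_{n+1}^{D+1}(0)-\rho_n^{D+1}(0)]_{D+1+h}\le CEn^{-1}t^{-1/2-D}.
\]
If $D<0$, sum from $n\asymp1/\delta$, where \eqref{eq:E} gives the bound
$CE$. If $D\ge0$, the increments are summable. Then $\int\chi f_n(0)\,dy$
converges locally uniformly on $\cP$, so its limit is holomorphic. By (C),
the limit is $\cD\int\chi\,dy$ on $\{c=\bar a\}$. This is a maximal totally
real subset of the convex set $\cP$, so the identity holds throughout
$\cP$. Thus $\rho_n^{D+1}(0)$ tends to zero against every test function,
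and we sum from $n$ to infinity.
\end{proof}

\subsection{Removing the average}

\begin{lemma}\label{lem:pointwise}
For each mode $\ell'$ and each $D\ge1$,
\[
 u_n(\ell')=\sum_\ell\cG_n^\ell\cD^\ell\sum_{r<D}n^{-r}\phi_r^\ell(\ell'-\ell)
 +O(t^{-D}\cM_n).
\]
\end{lemma}

\begin{proof}
We treat separately the frequencies in $y$ near $t\Lambda$ and away from
it. Fix large integers $M\ge D$ and $D'\ge D$. Let $\tilde u$ be the
displayed sum, restricted to $S=\{\ell:|\ell-\ell'|\le2M\}$ and extended to
$r<D'$. It differs from the displayed sum by $O(t^{-D}\cM_n)$. Choose a
cutoff $\chi$ with $\chi(0)=1$, and put
\[
 I(\xi)=\int\chi\,(u_n(\ell')-\tilde u)\,e^{-i\xi\cdot y}\,dy,\qquad
 d(\xi)=\min_{\ell\in S}|\xi-t\ell|.
\]

By \eqref{eq:KZ}, $(\partial_{y_j}-it\ell_j)u_n(\ell)$ is a combination of
neighboring modes, and its coefficients have bounded derivatives of all
orders in $y$. We integrate by parts $M$ times, each time in a coordinate
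$j$ maximizing $|\xi_j-t\ell_j|$ for the current mode. With
Proposition~\ref{prop:bound}, this bounds the contribution of $u_n(\ell')$
by $C\cM_nd(\xi)^{-M}$. The term $\ell$ of $\tilde u$ is $e^{it\ell\cdot y}$
times a function with all derivatives $O(\cM_n)$, so it contributes
$O(\cM_n|\xi-t\ell|^{-M})$. Hence the integral of $|I|$ over
$\{d(\xi)\ge t^{1/2}\}$ is $O(\cM_nt^{(m-M)/2})$.

Suppose now that $|\xi-t\ell|\le t^{1/2}$ with $\ell\in S$. The other terms
of $\tilde u$ contribute $O(\cM_nt^{-M})$. Note that
$u_n(\ell')/\cG_n^\ell=f_n^\ell(\ell'-\ell)$. We apply
Lemma~\ref{lem:weak} at the exponents $(a-\ell,c+\ell)$, with the test
function $\chi\cG_n^\ell e^{-i\xi\cdot y}$. Its $C^s$ norm is
$O(|\cG_n^\ell|t^{s/2})$. The shift does not change $\Xi$, so it changes
$\cM_n$ by a bounded factor. By \eqref{eq:E} we get
\[
 |I(\xi)|\le C\cM_n\bigl(t^{-M}+t^{C_M-D'/2}\bigr),
\]
where $C_M$ does not depend on $D'$. These frequencies fill a volume
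$O(t^{m/2})$. Choose first $M$ and then $D'$ large, and apply Fourier
inversion at $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $L$, Proposition~\ref{prop:decay} with $i=1$ restricts the series
for $F_N$ to $|\ell'|\le L+2D$, with error $O(t^{-D}\cM_N)$. Insert
Lemma~\ref{lem:pointwise}. For $|\ell|\le L$ the sum over $\ell'$ is
complete, and by \eqref{eq:Ar} it gives the terms of \eqref{eq:main}. The
finitely many remaining $\ell$ have $|\ell|>L$. By \eqref{eq:tropical} they
satisfy $|\cG_N^\ell|\le Ct^{\Re\lambda^\ell+h}\cM_N$, which is
$O(t^{-D}\cM_N)$ for large $L$.
\end{proof}

\subsection{The first coefficients and the corollaries}

The recursion gives, for $j\ne k$,
\begin{align*}
 \phi_1(e_j-e_k)&=-\frac{(a_k+1)(c_j+1)}{b(1-z_k/z_j)},\\
 -\phi_1(0)&=\frac{\lambda(1-\lambda)}2-\frac\lambda b
 +\frac2{b^2}\Bigl\{\sum_j\binom{a_j}2\binom{c_j}2+\sum_{j<k}a_jc_ja_kc_k\Bigr\}
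 +\frac1b\sum_{j\ne k}a_jc_k\phi_1(e_j-e_k).
\end{align*}
We also have $\gamma^{e_j-e_k}=\gamma\,a_jc_k/((a_k+1)(c_j+1))$ and
$(1-z_k/z_j)^{-1}=(1-iw_{jk})/2$. Substitution in \eqref{eq:Ar} gives
\eqref{eq:A1}.

\begin{proof}[Proof of Corollary~\ref{cor:roots}]
Here $a=c$ and $\tau=0$. By \eqref{eq:square} and \eqref{eq:tropical},
\[
 |\cG_N^\ell|\le C|\cG_N^0|(N\delta)^{-\sum_j\ell_j^2/b},
\]
and the exponent is at most $-4/\beta$ for $\ell\ne0$. By \eqref{eq:A1},
$\cA_1$ does not depend on the points. The case $D=2$ of
Theorem~\ref{thm:main} proves the first assertion.

For $m=2$, the modes $\pm(1,-1)$ give the cosine in \eqref{eq:two}, since
\eqref{eq:C} telescopes to
\[
 \mathcal C(q/2\mp1,q/2\pm1)
 =\mathcal C(q/2,q/2)\,\Gamma((q+2)/\beta)/\Gamma(q/\beta).
\]
It remains to find the leading term of $\cA_2$. Let
$s_k=(a_1+k)(a_2+k)$. Let $\varphi_{k,r}(w_{12}/2)^r$ be the term of degree
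$r$ in $\phi_r((k,-k))$, and put $\varphi_k=\sum_r\varphi_{k,r}t^{-r}$. In
top degree the recursion reads
\[
 bt(\varphi_k'-ik\varphi_k)=s_{-k}\varphi_{k+1}+s_k\varphi_{k-1}-2k^2\varphi_k.
\]
Up to $O(t^{-3})$ this gives
\[
 \varphi_0=1-\frac{(2-b)s_0s_1}{b^3t^2},\qquad
 \varphi_{\pm1}=\pm\frac{is_1}{bt}+\frac{(2-b)s_1}{b^2t^2},\qquad
 \varphi_{\pm2}=-\frac{s_1s_2}{2b^2t^2}.
\]
The corresponding weights $\gamma^\ell/\gamma$ are $1$, $s_0/s_1$ and
$s_0s_{-1}/(s_1s_2)$. The weighted sum is
$1-2\Delta_1\Delta_2/(b^3t^2)$. Since $w_{12}^2/4=d^{-2}-1/4$, the case
$D=3$ of Theorem~\ref{thm:main} proves \eqref{eq:two} if $\beta\ge2$ or
$\beta<2$ alike, because $(Nd)^{-3}=o((Nd)^{-2})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sine}]
Take all $a_j=c_j=b$. With respect to $\sigma^{\otimes m}$, the $m$th
correlation function of $N+m$ particles is $F_N/(\cA_0\cG_N^0)$ times a
constant asymptotic to $N^m$. At $\vt=x/N$ this ratio converges to
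$(2\pi)^m\rho^{(m)}(x)$; see \cite[Theorem~1.8 and its proof]{AN}. Divide
\eqref{eq:main} by $\cA_0\cG_N^0$ and let $N\to\infty$. Then
$N\delta\to d$ and $N^{-1}w_{jk}\to2/(x_j-x_k)$, while
\[
 \cG_N^\ell/\cG_N^0\longrightarrow
 e^{i\ell\cdot x}\prod_{j<k}|x_j-x_k|^{4\ell_j\ell_k/\beta}.\qedhere
\]
\end{proof}

\section{Smooth backgrounds}\label{sec:background}

For real $V$, a change of variables expresses $F_N[V]$ through the modes
$u_N(\ell)$, with an error smaller than any power of $N$. Such an error
survives continuation to complex $V$. We assume $V_0=0$, and write
$\mu=\sum_r\delta_{\theta_r}$, $\tilde\mu=\mu-N\sigma$ and
$\Fl(f)=\int f\,d\tilde\mu$.

\subsection{Moment bounds and a change of variables}

Put
$\cJ=\sum_{k\ge1}k^{-2}|\Fl(e^{ik\theta})|^2=2\int(\Im L_N)^2d\sigma$. For
real $s$, Morris's product gives
\[
 \E e^{s\Im L_N(\vt)}
 =\prod_{k=0}^{N-1}\prod_{l\ge1}\Bigl(1+\frac{s^2}{4(bk+l)^2}\Bigr)
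 \le e^{Cs^2\log N}.
\]
By Jensen's inequality in $\vt$, and by \eqref{eq:transfer} for the
positive weight $|Z_N|^p$, there is $p>1$ such that
\begin{equation}\label{eq:J}
 \E e^{\cJ/(C\log N)}\le C,\qquad\E|Z_N|^p\le CN^h.
\end{equation}
Since $|\Fl(V)|\le C\|V'\|_2\cJ^{1/2}$, H\"older's inequality gives
\begin{equation}\label{eq:crude}
 |F_N[V]|\le CN^{h'}
\end{equation}
on each bounded set of complex $V$, with $h'$ depending on that set.

For real $V$, put $g=\frac ib(V_+-V_-)$, $\varphi(x)=x+g(x)/N$ and
$\vt_j'=\varphi^{-1}(\vt_j)$. Note that
\begin{equation}\label{eq:Eshift}
 \cE^\ell(V)=\cE(V)-i\sum_j\ell_jg(\vt_j).
\end{equation}
We call a quantity \emph{regular} if it has a complete expansion in
nonnegative powers of $1/N$, in the $C^\infty$ topology in all its angles,
whose coefficients are continuous polynomials in $V$. The remainders must
be uniform on bounded sets of real $V$.

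\begin{lemma}\label{lem:transport}
For real smooth $V$ and large $N$,
\[
 F_N[V](\vt)=e^{\mathsf e}\,\E\bigl[Z_N(\vt')e^{\mathsf R/N}\bigr],\qquad
 \mathsf R=\int v_1\,d\tilde\mu+\iint v_2\,d\tilde\mu\,d\tilde\mu.
\]
Here $\mathsf e,v_1,v_2$ are deterministic and regular, and
$\mathsf e=\cE(V)+O(1/N)$. In particular $|\mathsf R|\le C(1+\cJ)$.
\end{lemma}

\begin{proof}
Substitute $\theta_r=\varphi(x_r)$, and put
\[
 k(x,y)=\log\frac{\sin\frac12(\varphi(x)-\varphi(y))}{\sin\frac12(x-y)}
 =\frac{g(x)-g(y)}{2N}\cot\frac{x-y}2
  -\frac{(g(x)-g(y))^2}{8N^2\sin^2\frac{x-y}2}+\cdots.
\]
This is smooth on $\T^2$, and $k(x,x)=\log\varphi'(x)$. The integrand of
$F_N(\vt')$ is multiplied by the exponential of
\[
 b\iint k\,d\mu\,d\mu+\int\Bigl\{V(\varphi(x))+(1-b)k(x,x)
 +\sum_j\Bigl[q_jk(x,\vt_j')+\frac{i(a_j-c_j)}{2N}(g(\vt_j')-g(x))\Bigr]\Bigr\}\mu(dx).
\]
Insert $\mu=N\sigma+\tilde\mu$. With $\mathsf s=\sum_{k\ge1}kV_kV_{-k}$,
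Fourier expansion gives
\begin{gather*}
 \int(g(x)-g(y))\cot\frac{x-y}2\,\sigma(dy)=-\frac{V(x)}b,\qquad
 \int V'g\,d\sigma=\frac{2\mathsf s}b,\\
 \iint\frac{(g(x)-g(y))^2}{4\sin^2\frac{x-y}2}\,d\sigma\,d\sigma=\frac{2\mathsf s}{b^2}.
\end{gather*}
By the first identity, the terms linear in $\tilde\mu$ cancel at order one.
Up to $O(1/N)$, the deterministic terms sum to
\[
 -\frac{\mathsf s}b+\frac{2\mathsf s}b
 +\sum_j\Bigl[-\frac{q_j}{2b}V(\vt_j)+\frac i2(a_j-c_j)g(\vt_j)\Bigr]=\cE(V).
\]
Regularity follows from Taylor's formula. The bound on $\mathsf R$ follows
by expanding $v_1$ and $v_2$ in Fourier series.
\end{proof}

\subsection{Real backgrounds to all orders}

Call a coefficient $p(\ell,V,\vt)$ \emph{tame} if it is holomorphic in
$V\in C^\infty(\T;\C)$ and smooth in $\vt\in\T^m$, and if each
$\vt$-derivative is $O(\jl^M)$. Here $M$ depends on the derivative, and the
bound is uniform on $K$ and on each bounded set of $V$.

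\begin{lemma}\label{lem:real}
For every $D$ there are finitely many tame coefficients $p_r$, with
$p_0=\gamma^\ell$, such that
\begin{equation}\label{eq:real}
 F_N[V]=\sum_{r\ge0}N^{-r}\sum_\ell e^{\cE^\ell(V)}p_r(\ell,V,\vt)\,u_N(\ell)
 +O(N^{-D}),
\end{equation}
uniformly on bounded sets of real $V$, when $N\delta$ is large enough.
\end{lemma}

\begin{proof}
We improve $D$ by one half at each step. For real $V$ the modulus of
$e^{\cE^\ell(V)}$ does not depend on $\ell$, so the series converge by
Proposition~\ref{prop:decay}. Lemma~\ref{lem:transport} and \eqref{eq:J}
give the statement for $D=-h$. Assume it for some $D$.

Take $V=\sum_{l\le d}s_lf_l$ with real smooth $f_l$. By \eqref{eq:crude}
and \eqref{eq:transfer}, all derivatives in $s$ of the remainder in
\eqref{eq:real} are $O(N^{h'})$, with $h'$ independent of their order. The
Landau--Kolmogorov interpolation inequality then bounds each fixed
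derivative by $O(N^{1/2-D})$. Differentiating at $s=0$, we obtain
\begin{equation}\label{eq:moments}
 \E\Bigl[Z_N\prod_{l\le d}\Fl(f_l)\Bigr]
 =\sum_rN^{-r}\sum_\ell\mathsf t_r(\ell,\vt;f_1,\dots,f_d)\,u_N(\ell)
 +O(N^{1/2-D}).
\end{equation}
The coefficients $\mathsf t_r$ are multilinear and obey the tame bounds.
Multilinear forms which are uniformly bounded on bounded sets of $C^\infty$
are bounded by some $C^s$ norm. So \eqref{eq:moments} extends, by Fourier
series, from products of functions to smooth kernels on $\T^d$.

Now expand $e^{\mathsf R/N}$ in Lemma~\ref{lem:transport} to a high finite
order. By \eqref{eq:J} the remainder is negligible. The term of order zero
is $F_N(\vt')=\sum_\ell\gamma^\ell u_N(\ell;\vt')$. Every other term
carries a factor $1/N$, so \eqref{eq:moments} expresses it through the
$u_N(\ell;\vt')$ with error $O(N^{-1/2-D})$.

It remains to move from $\vt'$ back to $\vt$. We have
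$\vt_j'=\vt_j+v(\vt_j)/N$, where $v=-g+O(1/N)$ is regular. The smooth
coefficients are moved by Taylor's formula. For the modes, use
\eqref{eq:KZ} along the segment $\vt_j(s)=\vt_j+sv(\vt_j)/N$, on which
chords change by factors $1+O(1/N)$. It takes the form
\[
 \frac d{ds}u_N(\ell)=-i\sum_j\ell_jg(\vt_j)\,u_N(\ell)+\frac1N\mathsf Hu_N(\ell).
\]
The operator $\mathsf H$ shifts modes by at most two, and its coefficients
are polynomials in $\ell$ with regular coefficients. Indeed, the
denominators of \eqref{eq:KZ} occur only in the quotients
$(v(\vt_j)-v(\vt_k))/(1-z_j(s)/z_k(s))$, which are smooth on the whole
torus. Iterate Duhamel's formula a finite number of times. This writes
$u_N(\ell;\vt')$ as $\exp(-i\sum_j\ell_jg(\vt_j))$ times a combination of
nearby modes at $\vt$, with leading term $u_N(\ell;\vt)$. Its coefficients
are iterated integrals of polynomials in $V$ and $\ell$ against factors
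$e^{is(g(\vt_j)-g(\vt_k))}$, so they are tame. By \eqref{eq:transfer}, the
remainder summed over $\ell$ is smaller than any prescribed power of $N$.
In view of \eqref{eq:Eshift}, we have proved \eqref{eq:real} for
$D+\frac12$.
\end{proof}

\subsection{Continuation to complex backgrounds}

\begin{proof}[Proof of Theorem~\ref{thm:background}]
For complex $V$, the factor $e^{\cE^\ell(V)}$ can grow exponentially in
$\ell$. We first discard the modes for which this happens, and then
continue.

In the scale coordinates of $(N,\vt)$, choose $i$ with
$x_i\ge m^{-1}\log(N/\nu)$. The blocks of $\pi_i$ then have diameter
$O(N^{-1/m})$. Given $D$, let
\[
 S=\Bigl\{\ell:\ |\ell|\le N^{1/m},\ \max_{I\in\pi_i}|\ell_I|\le L'\Bigr\}.
\]
For $L'$ large, Proposition~\ref{prop:decay} shows that the modes outside
$S$ contribute $O(N^{-D})$ to \eqref{eq:real}. Let $\widetilde F[V]$ be the
sum restricted to $S$. For $\ell\in S$ and complex $V$ in a bounded set,
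\[
 \Bigl|\sum_j\ell_jg(\vt_j)\Bigr|\le CL'+C|\ell|N^{-1/m}\le C.
\]
So $e^{\cE^\ell(V)}$ is bounded on $S$, and $\widetilde F[V]=O(\cM_N)$.

The function $s\mapsto(F_N-\widetilde F)[\Re V+s\Im V]$ is entire. It is
$O(N^{-D})$ on $[-2,2]$. By \eqref{eq:crude} it is $O(N^{h'})$ on
$|s|\le2$, with $h'$ independent of $D$. The two constants theorem in the
upper half disk bounds it at $s=i$ by $O(N^{h'-\varpi(D+h')})$, for an
absolute constant $\varpi>0$. For $D$ large this is $O(\cM_N/N)$. The terms
with $r\ge1$ in $\widetilde F$ are also $O(\cM_N/N)$. Hence
\[
 F_N[V]=\sum_{\ell\in S}e^{\cE^\ell(V)}\gamma^\ell u_N(\ell)+O(\cM_N/N).
\]
We may assume $L'\ge L$. Proposition~\ref{prop:decay} with $i=1$ restricts
the sum to $|\ell|\le L$, with error $O(\cM_N/(N\delta))$.
Lemma~\ref{lem:pointwise} with $D=1$ completes the proof.
\end{proof}

\subsection{Less regular backgrounds for positive weights}

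\begin{proposition}\label{prop:rough}
Let $(a,c)\in\cP$ with $c=\bar a$, and let $V\in H^s(\T)$ be real. Suppose
that $s>1$, or that $s>1/2$ and $\beta\le2$. Then
$F_N[V]\sim e^{NV_0+\cE(V)}\cA_0N^\lambda\cK$ as $N\delta\to\infty$.
\end{proposition}

\begin{proof}
Let $V_0=0$. Write $V=V^<+V^>$, where $V^<$ is the Fourier sum of order
$N^\epsilon$ and $\epsilon>0$ is small. Make the substitution of
Lemma~\ref{lem:transport} for $V^<$. Its first order bounds depend
polynomially on finitely many derivatives of $V^<$. Thus
$F_N[V](\vt)=e^{\cE(V)}\E[Z_N(\vt')e^X]$, where, with $f=V^>\circ\varphi$
and some $\epsilon'>0$,
\[
 X=\Fl(f)+N\int f\,d\sigma+O\bigl(N^{-\epsilon'}+N^{-1/2}\cJ\bigr).
\]
The map $\varphi$ is uniformly bi-Lipschitz. So $f$ is $O(N^{-\epsilon'})$
in $\dot H^{1/2}$, and also in $\dot H^1$ if $s>1$. From
$\int f\varphi'\,d\sigma=0$ we get
$N\int f\,d\sigma=-\int fg'\,d\sigma=O(N^{-\epsilon'})$.

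If $s>1$, then $|\Fl(f)|\le CN^{-\epsilon'}\cJ^{1/2}$. If $\beta\le2$, the
Jack polynomial expansion of Gorbunov \cite{Gor} is dominated termwise by
the Cauchy identity, and gives
$\E e^{\Fl(f)}\le\exp(b^{-1}\sum_{k\ge1}k|f_k|^2)$ for every real
$f\in H^{1/2}$. In both cases \eqref{eq:J} yields
$\E\exp(N^{\epsilon''}|X|)\le C$ for some $\epsilon''>0$. Here $\tau=0$, so
Theorem~\ref{thm:main} gives $F_N(\vt')\sim\cA_0N^\lambda\cK(\vt)$. The
probability density $Z_N(\vt')/F_N(\vt')$ therefore has $L^p$ norm
$O(N^h)$, and by H\"older's inequality the mean of $e^X$ under it tends to
one.
\end{proof}

\section{Further questions}\label{sec:questions}

\paragraph{Microscopic distances.}
Our results say nothing when $N\delta$ stays bounded. For nonnegative root
exponents that regime is described in \cite[Section~8]{CMNN}, and for two
points at $\beta=2$ in \cite{CK}. We do not treat it for complex exponents.
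We also do not address the critical moments of \cite{CMNN}.

\paragraph{The regularity of the background.}
The conjectures in \cite{FF} are stated for backgrounds of class $H^{1/2}$.
For $\beta\le2$, Proposition~\ref{prop:rough} covers every Sobolev space on
which the values $V(\vt_j)$ are defined. For $\beta>4$ the hypothesis
$H^{1/2}$ is insufficient even without singularities. An analogous
obstruction at $\beta=4$ is known; see \cite{Lam}.

To see this, take $q_1=q_2=\beta$ in \eqref{eq:two}. It shows that the pair
density of $N$ particles is a constant asymptotic to $N^2$ times
\[
 1+2\Gamma(1+2/\beta)^2(Nd)^{-4/\beta}\bigl(\cos N\omega+o(1)\bigr),
 \qquad Nd\to\infty.
\]
For bounded $Nd$ it is $O(N^2)$, by the Cauchy--Schwarz inequality.
Integration against $e^{iN\omega}$ gives
$\E|\Fl(e^{iN\theta})|^2\asymp N^{2-4/\beta}$. Let
$V=\sum_l2^{-ls}\cos(2^l\theta)$ with $1/2<s<1-2/\beta$. Then $V$ lies in
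$H^{s'}$ for all $s'<s$, but $\Fl(V)$ has unbounded variance. So
$\E e^{\Fl(V)}$ and $\E e^{-\Fl(V)}$ cannot both remain bounded.

We do not know whether $s>\max\{1/2,1-2/\beta\}$ suffices when $\beta>2$.
For complex exponents we have not determined the minimal regularity.

\end{document}
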